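\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}

\begin{document}

\begin{center}{\large\bf Components and singularities of the varieties of\\ parabolic representations of surface groups\\ and local Galois groups}\end{center}
\begin{center}
Claude\\
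Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}\scriptsize
{\bf Abstract.}
The representations of a surface group of genus at least $2$ in any parabolic subgroup of $\GL_n$ form an integral normal complete intersection, in which the representations with parabolic mold are dense. For the Galois group of any $p$-adic field we determine the irreducible components of all parabolic deformation rings, and we prove that these components and their special fibres are normal complete intersections. For the Borel subgroup the singularities are strongly $F$-regular in characteristic $p$ (except possibly for the field ${\mathbb Q}_2$), and for surface groups they are rational in characteristic $0$.
\end{quote}

\begin{quote}\scriptsize
{\it Mathematics Subject Classification}. Primary 14D20, 11F80; Secondary 14B05, 13A35.
\end{quote}

\bigskip

Reducible representations are usually studied together with an invariant flag. Nakamoto \cite{Nak} calls the algebra generated by a representation its {\it mold}. He constructed the moduli of representations whose mold is the algebra of upper triangular matrices, and he proposed to investigate it for particular groups. For free groups and free monoids it is smooth, and its topology was studied in \cite{NT}. One then wants to know what happens when the group has a relation. Is every triangular representation a limit of representations with Borel mold, and how singular is the space of all of them?

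In this paper we answer these questions for all parabolic molds and for two classes of groups: the fundamental groups $\pi_g$ of closed orientable surfaces of genus $g\ge2$, and the absolute Galois groups $G_K$ of finite extensions $K$ of ${\mathbb Q}_p$.

For the full matrix ring the answers are known. Simpson \cite{Sim} showed that $\Hom(\pi_g,\GL_n)$ is a normal complete intersection over ${\mathbb C}$. Liebeck and Shalev \cite{LS} found its dimension in every characteristic. Aizenbud and Avni \cite{AA} (for large genus) and Budur \cite{Bu} proved that its singularities are rational. B\"ockle, Iyengar and Pa\v{s}k\={u}nas \cite{BIP} proved that the framed deformation rings of $G_K$ are complete intersections, determined their components, and showed that these are normal. Pa\v{s}k\={u}nas and Quast \cite{PQ} treated other reductive groups.

Parabolic subgroups are not reductive, and there is a real obstacle. At the trivial representation in the Borel subgroup there are about $n^2/2$ obstructions, while the diagonal characters give only a linear number of parameters with which to avoid them. In genus one the expected answer is in fact false (Remark \ref{rem:genus1}). The ordinary lifting rings of Geraghty \cite{Ge} are built from triangular representations of $G_K$. For the trivial residual representation their components were described by Thorne \cite{Th} when $[K:{\mathbb Q}_p]>n(n-1)/2+1$, and a similar hypothesis is made in \cite[\S6.2]{ACC}.

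We need no such hypothesis. Let $P\subset\GL_n$ be a parabolic subgroup with $r$ diagonal blocks.
\begin{itemize}
\item For all $g\ge2$ and in every characteristic, $\Hom(\pi_g,P)$ is an integral normal local complete intersection of dimension $(2g-1)\dim P+r$. The representations with parabolic mold are dense in it (Theorem \ref{thm:surface}).
\item For all $K$ and all residual representations, the irreducible components of the $P$-valued framed deformation ring correspond to the characters of $\mu_{p^\infty}(K)^r$. Each component and its special fibre are normal complete intersections of the expected dimension (Theorem \ref{thm:galois}). The components of the ordinary lifting rings follow (Corollary \ref{cor:ord}).
\item For the Borel subgroup, $\Hom(\pi_g,P)$ has rational singularities in characteristic $0$. In characteristic $p$, both $\Hom(\pi_g,P)$ and the special fibres above are strongly $F$-regular, provided $K\ne{\mathbb Q}_2$ (Theorem \ref{thm:borel}).
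\end{itemize}
We use the results of \cite{BIP} and \cite{LS} for the diagonal blocks.

The key point is that, when the diagonal blocks are irreducible, the excess dimension of the space of extensions is at most the size of a rook placement on the obstructed blocks. This is at most $r-1$, however many obstructions there are. The proof, in the Appendix, combines the estimate of quadratic exponential sums by differencing, as in \cite{Bi}, with the two-sided orbits of the supercharacter theory of Andr\'e, Yan, Diaconis and Isaacs \cite{DI}. Bounding reducible loci by smaller parabolic subgroups is a device of \cite{Sim} and \cite{BIP}, and estimates for the loci where $H^2$ jumps are central in \cite{EG}. The use in Section 4 of weights to simplify commutator equations follows an idea of \cite{AA}.

\section{Parabolic molds}

In this section we introduce the schemes to be studied and their first properties.

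Let $n=n_1+\cdots+n_r$. Let $\cP$ be the algebra of block upper triangular matrices of this type and $\fu$ the ideal of matrices with zero diagonal blocks. Let $P=L\ltimes U$ be the unit group of $\cP$, where $L=\prod\GL_{n_a}$ and $U=1+\fu$. We write $\rho_1,\dots,\rho_r$ for the diagonal blocks of a representation $\rho$ in $P$. We say that $\rho$ has {\it parabolic mold} if its image generates $\cP$ as an algebra. This is an open condition.

We treat two cases together.
\begin{itemize}
\item[(S)] $\Gamma=\pi_g$ with $g\ge2$, and $k$ is an algebraically closed field. We put $d=2g-2$, $\varepsilon=1$, and $V(1)=V$ for a $\Gamma$-module $V$.
\item[(G)] $\Gamma=G_K$. We put $d=[K:{\mathbb Q}_p]$ and $\varepsilon=0$, and $V(1)$ is the cyclotomic twist. Let $\mu=\mu_{p^\infty}(K)$. Let $\cO$ be the ring of integers of a finite extension of ${\mathbb Q}_p$ containing the $|\mu|$-th roots of unity, with uniformizer $\varpi$ and residue field $k$. All representations and cochains are continuous.
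\end{itemize}
We put
\[
\delta_P=(d+1)\dim P+\varepsilon r,\qquad \delta_L=(d+1)\dim L+\varepsilon r .
\]

Let $\kappa=k$ in case (S), and let $\kappa$ be a finite or local field of characteristic $p$ in case (G). Let $V$ be a finite dimensional representation over $\kappa$. We use Poincar\'e and Tate duality (for local coefficient fields see \cite{BJ}, \cite{Ne}). The cup product
\[
H^i(\Gamma,V)\times H^{2-i}(\Gamma,V^*(1))\to H^2(\Gamma,\kappa(1))\cong\kappa
\]
is perfect, and $h^0-h^1+h^2=-d\dim V$. Hence
\begin{equation}\label{eq:Z1}
\dim Z^1(\Gamma,V)=(d+1)\dim V+h^2(V).
\end{equation}
Cohomology vanishes above degree $2$. For the finitely generated modules over coefficient rings that occur below, $H^2$ is finitely generated and commutes with tensor products.

In case (G), a representation $\bar\rho:\Gamma\to P(k)$ has a framed deformation ring $R_P$. It classifies the lifts with values in $P$ over complete local $\cO$-algebras. It is an algebra over the corresponding ring $R_L$ for the diagonal blocks. By class field theory, the characters $\det\rho_a$ make $R_L$ an $\cO[\mu^r]$-algebra. For a character $\chi:\mu^r\to\cO^\times$ we put
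\[
R_L^\chi=R_L\otimes_{\cO[\mu^r],\chi}\cO,\qquad R_P^\chi=R_P\otimes_{R_L}R_L^\chi .
\]

Here we quote the results for $r=1$.

\begin{theorem}[\cite{LS}, \cite{BIP}]\label{thm:known}
{\rm (S)} The variety $\Hom(\pi_g,\GL_n)$ has dimension $(d+1)n^2+1$, and it has only one component of this dimension.

{\rm (G)} The rings $R_{\GL_n}$ and $R^\chi_{\GL_n}$ are $\cO$-flat complete intersections of relative dimension $(d+1)n^2$. The rings $R^\chi_{\GL_n}$ and $R^\chi_{\GL_n}/\varpi$ are normal domains.
\end{theorem}

We define $X_L=\Spec A$ as follows.

In case (S) it is $\Hom(\Gamma,L)$. Each factor is a fibre of the product of commutators $\GL_{n_a}^{2g}\to{\rm SL}_{n_a}$, so it is locally defined by $n_a^2-1$ equations. By Theorem \ref{thm:known}, $X_L$ is an irreducible local complete intersection of dimension $\delta_L$.

In case (G) we fix the residual diagonal blocks and put $A=R_L^\chi/\varpi$, which does not depend on $\chi$. It is a completed tensor product of normal complete intersections over the perfect field $k$. By the Jacobian criterion it is again a normal complete intersection, of dimension $\delta_L$. It is the reduced quotient of $R_L/\varpi$.

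\begin{definition}
Choose (topological) generators $\gamma_1,\dots,\gamma_m$ of $\Gamma$. Let $F\to\Gamma$ be the corresponding map from a free (profinite) group, with kernel $N$. Let $A[u]$ be the polynomial ring in the entries of $m$ generic elements $u_i$ of $\fu$. Give weight $b-a$ to the entries in the block $(a,b)$.

The elements of $P(A[u])$ whose block $(a,b)$ has weight $b-a$ for all $a\le b$ form a group, which is profinite in case (G). So adding $u_i$ to the value at $\gamma_i$ of the universal representation in $L$ defines a representation $\rho$ of $F$. We put
\[
X_P=\Spec A[u]/(\text{entries of }\rho(\gamma)-1,\ \gamma\in N).
\]
Let $\fn\subset\fu$ be an ideal of $\cP$ which is a sum of blocks. We define $X_{\cP/\fn}$ in the same way, with $\cP/\fn$ in place of $\cP$.
\end{definition}

In case (S) we have $X_P=\Hom(\Gamma,P)$. In case (G) the completed local ring of $X_P$ at $\bar\rho$ is $R_P^\chi/\varpi$. The weights define an action of ${\mathbb G}_m$ which contracts $X_P$ onto the zero section $X_L$. So every non-empty closed invariant subset of $X_P$ contains a closed point of $X_L$.

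Let $X$ be of finite type over $A$, and let $x\in X$ have image $y\in X_L$. We put
\[
\delta(x)=\dim\overline{\{y\}}+{\rm tr.deg}\,\kappa(x)/\kappa(y).
\]
For a subset of $X$ we take the supremum. The ring $A$ is universally catenary, so $\delta(x)$ is the local dimension of $\overline{\{x\}}$ at any of its closed points which lies over a closed point of $X_L$.

By a {\it test point} we mean a closed point of $X_L$ or, in case (G), also a point $y$ with $\delta(y)=1$. In the last case $\kappa(y)$ is a local field. Every non-empty locally closed subset of $X_L$ contains a test point. The fibre of $X_P$ over a test point $y$ classifies the (continuous) representations in $P$ with the given diagonal blocks, over finite dimensional $\kappa(y)$-algebras.

\begin{lemma}\label{lem:lower}
Every irreducible component of $X_P$ has $\delta\ge\delta_P$. If $\delta(X_P)=\delta_P$, then $X_P$ is a local complete intersection. In case {\rm (G)}, $R_P$ and $R_P^\chi$ are then $\cO$-flat complete intersections of relative dimension $\delta_P$.
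\end{lemma}

\begin{proof}
In case (S), $X_P$ is defined by $\dim U$ equations in $X_L\times U^{2g}$. In case (G), the obstruction theory of \cite{Ma}, applied to $P\to L$, gives
\[
R_P\cong R_L[[x_1,\dots,x_s]]/(f_1,\dots,f_t),\qquad s=\dim Z^1(\Gamma,\fu),\quad t=h^2(\fu).
\]
By (\ref{eq:Z1}), $s-t=(d+1)\dim U$. This gives the lower bound. If equality holds, then $\varpi,f_1,\dots,f_t$ is a regular sequence, and the same is true over $R_L^\chi$. By the contraction it suffices to have checked the assertions about $X_P$ at closed points of $X_L$.
\end{proof}

\begin{definition}
A pair $a<b$ is {\it resonant} at $y\in X_L$ if there is a non-zero homomorphism $\rho_a\to\rho_b(1)$ over $\kappa(y)$. Such points form a closed subset $Y_{ab}$. We denote by $X_P^{\rm res}$ the inverse image in $X_P$ of $\bigcup Y_{ab}$.
\end{definition}

Let $M_{ab}=\Hom_A(\rho_b,\rho_a)$ be the block $(a,b)$ of $\fu$. By duality at the test points, $Y_{ab}$ is the support of $H^2(\Gamma,M_{ab})$. The conditions on $N$ for a cocycle of $F$ to descend to $\Gamma$ are linear in its values at the $\gamma_i$. So there is a finitely generated $A$-module $C_{ab}$ with
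\[
\Hom_A(C_{ab},D)=Z^1(\Gamma,M_{ab}\otimes D)
\]
for all finitely generated $A$-modules $D$.

\begin{lemma}\label{lem:bundle}
Suppose that the ideals $\fn'\subset\fn$ differ by the block $(a,b)$. Over $X_L\setminus Y_{ab}$ the morphism $X_{\cP/\fn'}\to X_{\cP/\fn}$ is, locally for the Zariski topology, a product with an affine space of dimension $(d+1)n_an_b$.
\end{lemma}

\begin{proof}
Let $s\in A$ annihilate $H^2(\Gamma,M_{ab})$. It then annihilates every $H^2(\Gamma,M_{ab}\otimes D)$.

Let $D\to D'$ be a surjection with kernel $D''$. The cokernel of $Z^1(M_{ab}\otimes D)\to Z^1(M_{ab}\otimes D')$ embeds in $H^2(M_{ab}\otimes D'')$. Hence $C_{ab}[1/s]$ is projective. Its rank is $(d+1)n_an_b$ by (\ref{eq:Z1}).

The block $(a,b)$ of a lift of the universal representation on $X_{\cP/\fn}$ is a cochain $x$ satisfying $dx=z$. Here $z$ is a $2$-cocycle made from the other blocks. It takes values in $M_{ab}\otimes D$, where $D$ is the part of weight $b-a$ of the coordinate ring. We can write $sz=dx_0$. After inverting $s$, translation by $x_0/s$ turns the equations for $x$ into the equations for a cocycle. So the morphism becomes the product with $\Spec\Sym C_{ab}[1/s]$.
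\end{proof}

Adding the blocks one at a time, we see that $X_P\setminus X_P^{\rm res}$ is an iterated affine bundle of rank $(d+1)\dim U$ over an open subset of $X_L$.

\section{Dimension of the resonant locus}

In this section we show that $X_P^{\rm res}$ is small. We call $y\in X_L$ {\it simple} if all the $\rho_a$ are absolutely irreducible at $y$. This is an open condition.

A {\it rook placement} is a set of pairs $a<b$ with distinct first entries and distinct second entries. As a graph on $\{1,\dots,r\}$ it is a union of disjoint paths. Let $\nu(y)$ be the largest size of a rook placement consisting of pairs resonant at $y$.

\begin{lemma}\label{lem:fibre}
The fibre of $X_P$ over a simple point $y$ has dimension at most $(d+1)\dim U+\nu(y)$. If $(a,b)$ is the only resonant pair and $b>a+1$, the dimension is at most $(d+1)\dim U$.
\end{lemma}

\begin{proof}
The fibres are cones, so their dimension is upper semicontinuous. We may therefore specialize $y$ to a simple test point with the same resonant pairs. Put $\kappa=\kappa(y)$.

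Let $(S,\fm)$ be the local ring of the fibre at its vertex. Write the universal representation as $(1+u)(\rho_1\oplus\cdots\oplus\rho_r)$. Then $du+u\cup u=0$. Modulo $\fm^2$ this identifies the tangent space with $Z^1(\Gamma,\fu)$. Modulo $\fm^3$ it shows that the cup square of the universal cocycle vanishes in $H^2(\Gamma,\fu)\otimes\fm^2/\fm^3$. So the tangent cone is contained in
\begin{equation}\label{eq:cone}
\{v\in Z^1(\Gamma,\fu)\mid v\cup v=0\text{ in }H^2(\Gamma,\fu)\}.
\end{equation}

Call the isomorphism class of $\rho_a$ the {\it colour} of $a$, and let $\tau$ denote the twist $V\mapsto V(1)$ on colours. Put $H(i,l)={\rm Ext}^1_\Gamma(l,i)$. The space $H^2(\Gamma,M_{ab}\otimes\kappa)$ is a line if $(a,b)$ is resonant, and zero otherwise. The products $H(\tau i,l)\times H(l,i)\to\kappa$ are perfect. Moreover
\[
\dim H(\tau i,l)=d\,\dim i\,\dim l+[l=\tau i]+[l=i],
\]
where a bracket is $1$ if the equality in it holds and $0$ otherwise. Thus (\ref{eq:cone}) is the product of the space of coboundaries with the cone of Proposition \ref{prop:quadrics}.

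If $\kappa(1)\cong\kappa$, then $\tau$ is the identity and $\dim H(i,i)\ge d+2\ge3$. This is hypothesis (A) of that proposition. Otherwise $\tau i=i$ implies $\dim i\ge2$, and hypothesis (B) holds. So (\ref{eq:cone}) has codimension at least $h^2(\fu)-\nu(y)$ in $Z^1(\Gamma,\fu)$. Now (\ref{eq:Z1}) gives the first assertion.

In the second situation there is a single equation. It is non-zero, because it contains the perfect pairing of the blocks $(a,a+1)$ and $(a+1,b)$.
\end{proof}

\begin{lemma}\label{lem:forest}
Let $y$ be simple, and let ${\mathcal F}$ be a forest on $\{1,\dots,r\}$. Suppose that for each edge $\{a,b\}$ the representations $\rho_a$ and $\rho_b$ are isomorphic over $\kappa(y)$ up to a power of the twist. Then
\[
\delta(y)\le\delta_L-\sum_{\{a,b\}\in{\mathcal F}}(dn_a^2+1+\varepsilon).
\]
\end{lemma}

\begin{proof}
Choose a root in each tree, including the isolated vertices. Let $B=A/y$. Let $B'\subset B$ be the image of the (completed) tensor product of the factors of $A$ belonging to the roots.

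Every other $\rho_a$ is obtained from a twist of a root by conjugation with an element of ${\rm PGL}_{n_a}(\kappa(y))$. So the $B'$-algebra $B''\subset B$ generated by the entries of all the $\rho_a(\gamma_i)$ has transcendence degree at most $\sum(n_a^2-1)$ over $B'$, the sum being over the non-roots. In case (S), $B=B''$. In case (G), $B$ is a quotient of the completion of $B''$ at a maximal ideal. In both cases
\[
\dim B\le\dim B'+\sum(n_a^2-1).
\]
The $a$-th factor of $A$ has dimension $(d+1)n_a^2+\varepsilon$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:dim}
\begin{enumerate}
\item[(1)] Let $x\in X_P^{\rm res}$ have image $y$. Then $\delta(x)\le\delta_P-1$. Equality is possible only if all of the following hold: we are in case {\rm (G)} with $d=1$; the point $y$ is simple and $\delta(y)=\delta_L-2$; there is exactly one resonant pair; and this pair is $(a,a+1)$ with $n_a=n_{a+1}=1$.
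\item[(2)] $\delta(X_P)=\delta_P$.
\item[(3)] The points of $X_P$ over non-simple points have $\delta<\delta_P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\dim P$, for all $\cO$ and all residual representations at once. Note that (2) follows from (1) and Lemmas \ref{lem:lower} and \ref{lem:bundle}.

First suppose that $y$ is simple. Apply Lemma \ref{lem:forest} to a largest rook placement ${\mathcal R}$ of resonant pairs. Together with Lemma \ref{lem:fibre} it gives
\[
\delta(x)\le\delta_P-\sum_{(a,b)\in{\mathcal R}}(dn_a^2+\varepsilon).
\]
This is at most $\delta_P-2$, unless $\varepsilon=0$, $d=1$, $\nu(y)=1$ and $n_a=n_b=1$. Consider this remaining case. If there are two resonant pairs, they form a forest, and $\delta(x)\le\delta_P-4+1$. If there is only one and $b>a+1$, the second part of Lemma \ref{lem:fibre} gives $\delta(x)\le\delta_P-2$. If $b=a+1$, then $\delta(x)=\delta_P-1$ forces $\delta(y)=\delta_L-2$.

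Next suppose that $y$ is not simple. Then, for some $a$ and some splitting $n_a=n'+n''$, the point $x$ is in the image of the projective $X_P$-scheme $W$ of invariant subspaces of rank $n'$ in $\rho_a$. Let $P'\subset P$ be the parabolic subgroup obtained by splitting this block. We have
\[
\delta_{P'}+n'n''=\delta_P-(dn'n''-\varepsilon)\le\delta_P-1.
\]

In case (S), $W=P\times^{P'}X_{P'}$. In case (G), let $w$ be a closed point of $W$ over the closed point of $X_L$. Extend $\cO$ so that $w$ is rational, and trivialize the invariant subspace by the big cell of the Grassmannian. The completed local ring of $W$ at $w$ is then a quotient of a power series ring in $n'n''$ variables over $R_{P'}/\varpi$, for a suitable residual representation. Every irreducible component of a closed ${\mathbb G}_m$-invariant subset of $W$ contains such a point $w$.

So in both cases induction gives $\delta(W)\le\delta_{P'}+n'n''$, which proves (3). A non-zero map $\rho_a\to\rho_b(1)$ induces a non-zero map between some graded pieces of the refined flag. Hence a point of $W$ which is resonant for $P$ is resonant for $P'$. By induction such points have
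\[
\delta\le\delta_{P'}-1+n'n''\le\delta_P-2.
\]
This completes the proof of (1).
\end{proof}

\section{Normality and irreducible components}

In this section we prove the main results for arbitrary $P$.

\begin{proposition}\label{prop:generic}
The scheme $X_P$ is an irreducible local complete intersection, and its generic point has parabolic mold.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lower} and Proposition \ref{prop:dim}, $X_P$ is a local complete intersection and $X_P\setminus X_P^{\rm res}$ is dense in it. This open set is irreducible by Lemma \ref{lem:bundle}.

At the generic point the $\rho_a$ are absolutely irreducible by Proposition \ref{prop:dim}(3). They are pairwise non-isomorphic by Lemma \ref{lem:forest}. So the algebra ${\mathcal A}$ generated by $\rho$ maps onto $\cP/\fu$.

By Lemma \ref{lem:bundle}, the block $(a,a+1)$ is the generic element of a space of cocycles of dimension $(d+1)n_an_{a+1}$. The coboundaries have smaller dimension, so the extension of $\rho_{a+1}$ by $\rho_a$ does not split.

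The bimodule $\fu/\fu^2$ is the sum of the blocks $(a,a+1)$, which are simple and pairwise non-isomorphic. If the image of ${\mathcal A}\cap\fu$ missed one of them, ${\mathcal A}$ would act semisimply on the corresponding extension. So ${\mathcal A}$ maps onto $\cP/\fu^2$, and hence ${\mathcal A}=\cP$.
\end{proof}

We already know that $X_L$ is normal in case (G). The next lemma gives this in case (S); over ${\mathbb C}$ it is in \cite{Sim}.

\begin{lemma}\label{lem:levi}
The scheme $\Hom(\pi_g,\GL_n)$ is normal in every characteristic.
\end{lemma}

\begin{proof}
At a point $\rho$, the cokernel in ${\mathfrak{gl}}_n$ of the differential of the product of commutators is $H^2(\Gamma,{\rm ad}\,\rho)$. This is dual to ${\rm End}_\Gamma(\rho)$. So the scheme is smooth where ${\rm End}_\Gamma(\rho)=k$.

Any other point is conjugate into $X_{P'}$ for a maximal parabolic subgroup $P'$, with blocks $n'$ and $n''$. There it lies in a proper closed subset, by Proposition \ref{prop:generic}. So these points have codimension at least $dn'n''\ge2$. A local complete intersection which is regular in codimension one is normal.
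\end{proof}

\begin{proposition}\label{prop:normal}
The scheme $X_P$ is normal.
\end{proposition}

\begin{proof}
It suffices to prove regularity in codimension one. Outside $X_P^{\rm res}$, the scheme $X_P$ is smooth over the normal scheme $X_L$. It remains to treat a point $x$ in the equality case of Proposition \ref{prop:dim}(1). Thus $K={\mathbb Q}_p$, and $\rho_a,\rho_{a+1}$ are characters.

Let $\fn$ be the sum of all the blocks of $\fu$ except $(a,a+1)$. Put $C=C_{a,a+1}$ and $X'=X_{\cP/\fn}=\Spec\Sym C$. By Lemma \ref{lem:bundle}, $X_P\to X'$ is smooth at $x$ of relative dimension $2(\dim U-1)$. So the image $x'$ of $x$ has $\delta(x')\ge\delta_L+1$, and it suffices to show that $X'$ is regular at $x'$.

The two characters contribute a factor $A_0=k[[t_1,t_2,t_3,t_4]]$ to $A$. Let $\fm$ be its maximal ideal. We choose the coordinates so that the locus $\rho_a=\rho_{a+1}(1)$ is defined by $\fq=(t_1,t_2)$. Then $y$ is the prime $\fq A$, and $A_y$ is regular with parameters $t_1,t_2$.

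The module $C$ is the base change of an $A_0$-module $C_0$. By (\ref{eq:Z1}), $C_0$ has fibres of dimension $3$ at all the test points of $V(\fq)$. So it has three generators $v_1,v_2,v_3$, and all the relations $\sum g_iv_i$ have $g_i\in\fq$.

We claim that some relation has a coefficient outside $\fm^2$. Otherwise every cocycle $v\in Z^1(\Gamma,k(1))$ would lift along every first order deformation of the two characters defined by $A_0$. The obstruction is $t\cup v$, where $t\in H^1(\Gamma,k)$ is the difference of the two deformations. We can take $t\ne0$, and this contradicts duality.

Since $\delta(x')\ge\delta(y)+3$, the point $x'$ is the generic point of the fibre ${\mathbb A}^3$ over $y$. So $\cO_{X',x'}$ is a quotient of the two-dimensional regular local ring $A[v_1,v_2,v_3]_{(t_1,t_2)}$. By the claim, the kernel contains an element outside the square of the maximal ideal. Moreover $x'$ is not a generic point of $X'$, because it is resonant. Hence $\cO_{X',x'}$ is a discrete valuation ring.
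\end{proof}

We can now state the results for the two classes of groups.

\begin{theorem}\label{thm:surface}
Let $g\ge2$, let $k$ be any algebraically closed field, and let $P\subset\GL_n$ be a parabolic subgroup with $r$ blocks. Then $\Hom(\pi_g,P)$ is an integral normal local complete intersection of dimension $(2g-1)\dim P+r$. The representations with parabolic mold form a dense open subset.
\end{theorem}

\begin{proof}
This is Propositions \ref{prop:generic} and \ref{prop:normal} in case (S).
\end{proof}

\begin{theorem}\label{thm:galois}
Let $K$ be any finite extension of ${\mathbb Q}_p$. Let $P\subset\GL_n$ be a parabolic subgroup with $r$ blocks, and let $\bar\rho:G_K\to P(k)$ be any representation.
\begin{enumerate}
\item[(1)] The ring $R_P$ is a reduced $\cO$-flat complete intersection of relative dimension $([K:{\mathbb Q}_p]+1)\dim P$.
\item[(2)] Its irreducible components are the $\Spec R_P^\chi$, one for each character $\chi:\mu^r\to\cO^\times$.
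\item[(3)] The rings $R_P^\chi$ and $R_P^\chi/\varpi$ are normal domains and complete intersections. The generic point of each of them has parabolic mold.
\end{enumerate}
\end{theorem}

\begin{proof}
Flatness, the dimensions and the complete intersection property follow from Lemma \ref{lem:lower} and Proposition \ref{prop:dim}.

The ring $R_P^\chi/\varpi$ is the completion of an excellent normal local ring, by Proposition \ref{prop:normal}. So it is a normal domain. Since $\varpi$ is a non-zero divisor, $R_P^\chi$ is a normal domain too. By flatness $R_P$ embeds in $R_P[1/p]=\prod_\chi R_P^\chi[1/p]$. This gives reducedness and (2).

The generic point of $R_P^\chi/\varpi$ maps to that of $X_P$. The last assertion therefore follows from Proposition \ref{prop:generic} and the openness of the condition.
\end{proof}

\begin{remark}\label{rem:genus1}
The bound $g\ge2$ is sharp, for the reason behind Higman's lower bound on the class number of the unitriangular group. Let $n=3m$, and consider the block unitriangular matrices with three diagonal blocks of size $m$. The commuting pairs among them are defined by $m^2$ equations in $6m^2$ variables. So for the Borel subgroup $B$, the scheme $\Hom({\mathbb Z}^2,B)$ has dimension at least $5m^2$. For $m\ge10$ this exceeds $\dim B+n=9m(m+1)/2$.
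\end{remark}

\section{The Borel case}

In this section $P=B$ is the group of upper triangular matrices and $L$ is the diagonal torus. The following theorem goes further than normality.

\begin{theorem}\label{thm:borel}
\begin{enumerate}
\item[(1)] For $g\ge2$, the scheme $\Hom(\pi_g,B)$ is strongly $F$-regular in characteristic $p$, and it has rational singularities in characteristic $0$.
\item[(2)] For $K\ne{\mathbb Q}_2$, all the rings $R_B^\chi/\varpi$ are strongly $F$-regular.
\end{enumerate}
\end{theorem}

We need some preparation. The properties in question are open. By the contraction, it suffices to examine $X_B$ at a closed point $\rho_1\oplus\cdots\oplus\rho_n$ of $X_L$.

Let $T\subset H^1(\Gamma,k)$ be the tangent space of one factor of $X_L$. In case (S) it is all of $H^1(\Gamma,k)$. In case (G) it consists of the classes that vanish on $\mu$, and it has dimension $d+1$.

As in Lemma \ref{lem:fibre}, the tangent cone of $X_B$ is contained in the cone $Z\subset T^n\oplus Z^1(\Gamma,\fu)$ defined by the quadrics
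\[
f_{ab}=\sum_{a\le j\le b}v_{aj}\cup v_{jb}\qquad((a,b)\text{ resonant}).
\]
Here $v_{aa}\in T$, and $v_{ab}$ for $a<b$ is the cohomology class of the entry $(a,b)$.

Choose linearly independent $e,e'\in T$. Choose $e^*,e'^*\in H^1(\Gamma,k(1))$ dual to them under the cup product. If $k(1)\cong k$, we require in addition that the cup product vanish on the plane spanned by $e$ and $e'$.

This is possible. If $k(1)\cong k$, our hypotheses give $d\ge2$, so $\dim T\ge3$. Moreover the cup product is alternating on $T$. For $p=2$ in case (G), this follows from $t\cup t=t\cup(-1)$ and $-1\in\mu$.

Let $\theta$ be a linear form on $T$ with $\theta(e)=0$ and $\theta(e')=1$. Put
\[
\Delta=\prod_{(a,b)\ {\rm resonant}}\bigl(\theta(v_{aa})-\theta(v_{bb})\bigr).
\]
The quadric $f_{ab}$ is the sum of $(v_{aa}-v_{bb})\cup v_{ab}$ and of terms involving only shorter pairs. So $Z$ is smooth where $\Delta\ne0$.

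We restrict the quadrics to a linear subspace, on which $v_{ab}$ is the sum of the following contributions:
\begin{itemize}
\item $x_{ab}e+x'_{ab}e'$, if $a\le b$ and $\rho_a=\rho_b$;
\item $y_{ab}e^*+y'_{ab}e'^*$, if $(a,b)$ is resonant.
\end{itemize}
If both conditions hold, the four vectors are independent by the choice of $e$ and $e'$. If neither holds, $v_{ab}=0$. On this subspace $\Delta$ involves only the variables $x'_{aa}$, and
\begin{equation}\label{eq:restricted}
f_{ab}=\sum_{\substack{a\le j<b\\ \rho_j=\rho_a}}(x_{aj}y_{jb}+x'_{aj}y'_{jb})
-\sum_{\substack{a<j\le b\\ \rho_j=\rho_b}}(y_{aj}x_{jb}+y'_{aj}x'_{jb})+\cdots,
\end{equation}
where the omitted terms involve only the variables $y$ and $y'$.

\begin{lemma}\label{lem:leading}
There is a monomial order for which the leading monomials of the polynomials {\rm (\ref{eq:restricted})} are squarefree and pairwise coprime, and do not involve the variables $x'_{aa}$.
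\end{lemma}

\begin{proof}
We compare monomials first by total degree, then by three weights in succession, and then by any monomial order.

The first weight is the degree in the variables $x,x'$. It removes the omitted terms.

The second weight is $-a$ for $x_{ab}$ and $y'_{ab}$, and $b$ for $y_{ab}$ and $x'_{ab}$. In $f_{ab}$, the terms $x_{aj}y_{jb}$ and $y'_{aj}x'_{jb}$ have weight $b-a>0$. The other displayed terms have weight $0$. So only these two kinds of terms remain. We call $x$ and $y'$ {\it left} variables, and $y$ and $x'$ {\it right} variables.

Let $\alpha(j)$ be the number of $j'\le j$ with $\rho_{j'}=\rho_a$, and let $\beta(j)$ be the number with $\rho_{j'}=\rho_b$. Give the term $x_{aj}y_{jb}$ the {\it level} $\alpha(j)+\beta(j)$. Give the term $y'_{aj}x'_{jb}$ the level $\alpha(j-1)+\beta(j)$. Since $\rho_a=\rho_b(1)$, either variable of a term determines the functions $\alpha,\beta$ and the level.

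List the remaining terms of $f_{ab}$ by increasing $j$, with $y'_{aj}x'_{jb}$ first if both occur for the same $j$. Their levels are then consecutive integers. They start at $\alpha(a)+\beta(a)$ with $x_{aa}y_{ab}$, and end at $\alpha(b-1)+\beta(b)$ with $y'_{ab}x'_{bb}$. Hence exactly one term has the level
\begin{equation}\label{eq:level}
m=\alpha(a)+\beta(b)-1,
\end{equation}
and it is not the last one.

As the third weight, give $2(m+1)\alpha(a)-(m+1)^2$ to a left variable of level $m$ with first index $a$. Give $2(m+1)\beta(b)$ to a right variable of level $m$ with second index $b$. A variable that occurs in no remaining term gets weight $0$. A term of level $m$ in $f_{ab}$ then has weight
\[
(\alpha(a)+\beta(b))^2-(m+1-\alpha(a)-\beta(b))^2 .
\]
So the term satisfying (\ref{eq:level}) is the leading one.

Its left variable determines $a$ and $m$, hence $\beta(b)$ by (\ref{eq:level}), and hence $b$. Likewise its right variable determines $b$ and then $a$. So no variable occurs in two leading terms. The variable $x'_{bb}$ occurs only in last terms.
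\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
By Lemma \ref{lem:leading}, the $f_{ab}$ together with $\Delta$ (if it is not constant) form a regular sequence, since their restrictions do. By (\ref{eq:Z1}), $\dim Z=\delta_B$.

Suppose that $k$ has characteristic $p$, and let $q$ be a large power of $p$. The leading monomial of the restriction of $\Delta\prod f_{ab}^{q-1}$ has all its exponents less than $q$. So this polynomial is not in the ideal generated by the $q$-th powers of the coordinates. Since $Z$ is smooth where $\Delta\ne0$, Glassbrenner's criterion \cite{Gl} shows that $Z$ is strongly $F$-regular.

In characteristic $0$ we spread out $Z$ over a finitely generated ring. The same argument applies to its general closed fibres, so $Z$ has rational singularities by \cite{Sm}.

In both cases $Z$ is a normal cone, hence integral. It has the same dimension as the tangent cone, so it equals the tangent cone. Now we use the deformation to the tangent cone. Rational singularities deform \cite{El}. So does $F$-rationality, and for $F$-finite Gorenstein rings it is equivalent to strong $F$-regularity \cite{HH}. Hence $X_B$ has the asserted property at our point, and therefore everywhere. In case (G) the property passes to the completions $R_B^\chi/\varpi$.
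\end{proof}

We do not know whether (2) holds for $K={\mathbb Q}_2$. We end the section with two applications of the results of Section 3.

\begin{corollary}
For $g\ge2$, the moduli ${\rm Ch}_n(\pi_g)_B\otimes k$ of representations with Borel mold of \cite{Nak} is smooth and irreducible of dimension $(g-1)n(n+1)+n+1$. Every upper triangular representation of $\pi_g$ is a limit of representations with Borel mold.
\end{corollary}

\begin{proof}
A representation with Borel mold has distinct diagonal characters, so it is not resonant. These representations therefore form a smooth dense open subset of $X_B$. By \cite{Nak}, this subset is a principal $B/{\mathbb G}_m$-bundle over the moduli.
\end{proof}

Now let $\bar\rho$ be the trivial representation of $G_K$, fix $\chi$, and put $S=R_{\GL_n}\widehat\otimes_{\cO}R_L^\chi$. Let ${\mathcal G}$ be the closed subscheme of the flag scheme over $S$ on which the flag is invariant and $G_K$ acts on its graded pieces by the universal characters. The {\it ordinary lifting ring} $R^{\rm ord}$ is the image of $S$ in $H^0({\mathcal G},\cO_{\mathcal G})$.

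\begin{corollary}\label{cor:ord}
For all $K$ and $n$, the ring $R^{\rm ord}$ is an $\cO$-flat domain of dimension
\[
1+n^2+[K:{\mathbb Q}_p]\,n(n+1)/2 .
\]
Its special fibre is irreducible and generically reduced.
\end{corollary}

\begin{proof}
Up to an unramified extension of $\cO$, the completed local rings of ${\mathcal G}$ at closed points are power series rings in $n(n-1)/2$ variables over $R_B^\chi$. By Theorem \ref{thm:galois}, ${\mathcal G}$ is flat of the stated dimension, and ${\mathcal G}$ and its special fibre are normal. They are connected, because they are projective over $S$ and their fibre over the closed point is the flag variety. So both are integral.

Consider the open subset of $\Spec S$ where the $n$ characters are pairwise distinct. There the flag is unique over any base, since there are no homomorphisms between distinct characters. So over this subset ${\mathcal G}\to\Spec S$ is a proper monomorphism, and ${\mathcal G}\to\Spec R^{\rm ord}$ is an isomorphism. The direct sum of the universal characters shows that this subset meets the special fibre of ${\mathcal G}$. The assertions follow.
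\end{proof}

\section{Appendix}

Here we prove the estimate on quadrics that was used in Lemma \ref{lem:fibre}.

Let $\kappa$ be a field, and let $\tau$ be a permutation of a set of colours. Give each $a\in\{1,\dots,r\}$ a colour $[a]$. Suppose that we are given finite dimensional spaces $H(i,l)$ and perfect pairings
\[
\langle\ ,\ \rangle:H(\tau i,l)\times H(l,i)\to\kappa .
\]
Call $a<b$ {\it resonant} if $[a]=\tau[b]$. Let $t$ be the number of resonant pairs, and let $\nu$ be the largest size of a rook placement consisting of them. On $E=\bigoplus_{a<b}H([a],[b])$ consider the quadrics
\[
f_{ab}(v)=\sum_{a<j<b}\langle v_{aj},v_{jb}\rangle\qquad((a,b)\text{ resonant}).
\]

\begin{proposition}\label{prop:quadrics}
Assume one of the following.
\begin{itemize}
\item[(A)] $\tau$ is the identity, and $\dim H(i,i)\ge3$ for all $i$.
\item[(B)] $\dim H(\tau i,l)\ge2[l=\tau i]+2[l=i]$ for all $i$ and $l$.
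\end{itemize}
Then the cone $Z\subset E$ defined by the $f_{ab}$ has codimension at least $t-\nu$.
\end{proposition}

Only finitely many pairings occur. We spread them out over a finitely generated ring, keeping them perfect. The dimension of a cone is upper semicontinuous, so we may assume that $\kappa={\mathbb F}_q$. Before the proof we need two lemmas.

Let $\fh$ be the algebra of strictly upper triangular $r\times r$ matrices supported on the pairs with $[a]=[b]$. The strictly upper triangular matrices supported on the resonant pairs form an $\fh$-bimodule. Let $\Xi$ be its dual. We write $\xi\in\Xi$ as an array $(\xi_{ab})$ indexed by the resonant pairs.

The group $1+\fh$ acts on both sides of $\Xi$. On one side it adds to a row multiples of earlier rows of the same colour. On the other side it adds to a column multiples of later columns of the same colour. Entries outside the range $a<b$ are discarded. Put $s(\xi)=\dim(\fh\xi+\xi\fh)$.

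The first lemma is standard in supercharacter theory \cite{DI}.

\begin{lemma}\label{lem:orbits}
The two-sided orbit of $\xi$ has $q^{s(\xi)}$ elements. The number of orbits is at most $Cq^\nu$, where $C$ depends only on $r$.
\end{lemma}

\begin{proof}
The one-sided orbits are $\xi+\fh\xi$ and $\xi+\xi\fh$. Counting the pairs $(g,g')$ with $g\xi=\xi g'$ shows that the two-sided orbit has $|\fh\xi|\,|\xi\fh|/|\fh\xi\cap\xi\fh|$ elements.

Take the last non-zero entry of the first non-zero row. Use it to clear the rest of its row and of its column, and continue with the later rows. This shows that every orbit contains an array supported on a rook placement.
\end{proof}

For $\xi\in\Xi$ put
\[
Q_\xi=\sum\xi_{ab}f_{ab},\qquad
\gamma(v,w)=\sum_{a<j<b}\xi_{ab}\langle v_{aj},w_{jb}\rangle .
\]
The polar form of $Q_\xi$ is $B_\xi(v,w)=\gamma(v,w)+\gamma(w,v)$.

\begin{lemma}\label{lem:rank}
We have $\rk B_\xi\ge2s(\xi)$.
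\end{lemma}

\begin{proof}
Decompose the first argument $v$ according to the second index of its entries, and the second argument $w$ according to the first index. The form $\gamma(v,w)$ pairs the $j$-th part of $v$ only with the $j$-th part of $w$. The form $\gamma(w,v)$ pairs $v_{aj}$ only with entries $w_{j'a}$, and here $j'<a<j$. So $B_\xi$ is block triangular, with the same diagonal blocks as $\gamma$. Hence
\begin{equation}\label{eq:tri}
\rk B_\xi\ge\rk\gamma .
\end{equation}

Suppose that (B) holds. Let $r_{j,i}$ be the rank of the matrix $(\xi_{ab})$ with $a<j<b$, $[a]=\tau i$ and $[b]=i$. The form $\gamma$ is the direct sum of the tensor products of these matrices with perfect pairings. So
\[
\rk\gamma=\sum_{j,i}r_{j,i}\dim H(\tau i,[j]).
\]
By the description of the two actions, the dimensions of $\xi\fh$ and $\fh\xi$ are, in some order,
\[
\sum_{[j]=\tau i}r_{j,i}\qquad\text{and}\qquad\sum_{[j]=i}r_{j,i}.
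\]
Hence $\rk\gamma\ge2(\dim\xi\fh+\dim\fh\xi)\ge2s(\xi)$, and (\ref{eq:tri}) finishes this case.

Suppose that (A) holds. Restricting $B_\xi$ to the entries $v_{ab}$ with $[a]=[b]$ cannot increase its rank. The restriction is an orthogonal sum over the colours, and $s(\xi)$ is also a sum over the colours. So we may assume that there is only one colour $i$.

Put $H=H(i,i)$ and $h=\dim H\ge3$. Then $E=\fh\otimes H$, and $\gamma$ is the tensor product of the form $\beta(x,x')=\xi(xx')$ on $\fh$ with a perfect pairing. Let $N$ and $N'$ be the left and right kernels of $\beta$. Put
\[
D=\rk\beta,\qquad D'=\dim N/(N\cap N').
\]
The annihilator of $\fh\xi+\xi\fh$ is $N\cap N'$, so $s(\xi)=D+D'$.

By (\ref{eq:tri}), $\rk B_\xi\ge hD$. The subspace $N\otimes H$ is totally isotropic for $B_\xi$. On it the map $v\mapsto B_\xi(v,\cdot)=\gamma(\cdot,v)$ has rank $hD'$. So also $\rk B_\xi\ge2hD'$. Combining the two bounds, we obtain
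\[
\rk B_\xi\ge\tfrac23\,hD+\tfrac13\cdot2hD'=\tfrac{2h}{3}\,s(\xi)\ge2s(\xi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quadrics}]
Let $\psi$ be a non-trivial additive character of ${\mathbb F}_q$. In every characteristic,
\[
\Bigl|\sum_{v\in E}\psi(Q_\xi(v))\Bigr|^2
=\sum_w\psi(Q_\xi(w))\sum_v\psi(B_\xi(v,w))
\le q^{2\dim E-\rk B_\xi}.
\]
By Lemmas \ref{lem:rank} and \ref{lem:orbits},
\[
|Z({\mathbb F}_q)|=q^{-t}\sum_{\xi\in\Xi}\sum_{v\in E}\psi(Q_\xi(v))
\le q^{\dim E-t}\sum_{\xi\in\Xi}q^{-s(\xi)}
\le Cq^{\dim E-t+\nu},
\]
because each orbit contributes $1$ to the last sum. This holds over every finite extension of ${\mathbb F}_q$ with the same $C$. The Lang--Weil estimate gives $\dim Z\le\dim E-t+\nu$.
\end{proof}

\end{document}
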